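\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\ord}{\mathrm{ord}}
\DeclareMathOperator{\Tate}{Tate}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\CT}{CT}

\title{Ordinary modular forms and a uniform bound for companion points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A newform of weight at least two without complex multiplication is expected never to have a $p$-adic Galois representation which is split at $p$. For $N$ squarefree and $p\geq 7$, we show that the number of exceptions on $\Gamma_0(N)$, in all weights together, is $O(p^4N^{1+\epsilon})$. In particular, for almost every $k$ no newform of weight $k$ and level $N$ is split at any prime between $7$ and $k^{1/5}$.
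\end{abstract}

\maketitle

\section{Introduction}

This paper bounds the number of ordinary newforms whose critical refinement has a companion point on the eigencurve. The bound covers all weights at once, is polynomial in the prime and nearly linear in the level, and needs no hypothesis on residual representations. Each companion point forces a small congruence between two spaces of $p$-adic forms of weight one. We show that these congruences add up, and that their total is limited by the archimedean size of an algebraic determinant.

Fix a prime $p$ and an embedding $\bar\Q\subset\bar\Q_p$. Let $f$ be a normalized cuspidal newform of weight $k\geq2$ on $\Gamma_0(N)$, with $p$-adic Galois representation $\rho_f$. Call $f$ \emph{split at $p$} if $\rho_f|_{G_{\Q_p}}$ is a sum of two characters. Greenberg asked whether a split form must have complex multiplication, and Coleman \cite{Col} raised the corresponding question about the operator $\theta=q\,d/dq$. The two are linked by a theorem of Breuil and Emerton \cite[Theorem 1.1.3]{BE}: an ordinary $f$ is split at $p$ exactly when its critical refinement is $\theta^{k-1}g$ for an overconvergent form $g$ of weight $2-k$. Bergdall \cite{Ber} showed that this happens exactly when the eigencurve is ramified over weight space at the critical refinement.

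From now on $N$ is squarefree. There are then no newforms with complex multiplication, so no split forms are expected. Let $s_k(N,p)$ be the number of newforms in $S_k(\Gamma_0(N))$ which are split at $p$. Galois conjugate forms are counted separately, so every prime above $p$ in every Hecke field is taken into account. Put $\psi(N)=\prod_{\ell\mid N}(\ell+1)$.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $c$ such that, for every squarefree $N\geq1$ and every prime $p\geq7$,
\[
\sum_{k\geq2}s_k(N,p)\leq c\,p^4\,\psi(N)\log 2N.
\]
\end{theorem}

The uniformity lets the prime and the level grow with the weight.

\begin{corollary}\label{cor:main}
Let $X\geq2$.
\begin{enumerate}
\item[(a)] Fix a squarefree $N$. For all but $O_N(X/\log X)$ weights $k\leq X$, no newform in $S_k(\Gamma_0(N))$ is split at any prime $p$ with $7\leq p\leq X^{1/5}$.
\item[(b)] Let $0<\delta<1$. For all but $O(X^{1-\delta}(\log X)^2)$ weights $k\leq X$, we have $s_k(N,p)=0$ for every squarefree $N$ and every prime $p\geq7$ with $N^2p^5\leq X^{1-\delta}$.
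\end{enumerate}
\end{corollary}

We recall what was known. For elliptic curves, Greenberg's question is answered by Serre--Tate theory; for other forms of weight two see Hida \cite{Hid2} and Zhao \cite{Zha}. In higher weight, Emerton \cite{Eme} related it to a $p$-adic variational Hodge conjecture. Reduction modulo $p$ often shows that a form is not split, but this test already fails in level one when there is a companion form modulo $p$ \cite{Gro}. For forms congruent to forms with complex multiplication there are criteria in terms of class groups \cite{CWE}; see \cite{Mak} for an Eisenstein setting.

The closest result is that of Ghate and Vatsal \cite{GV}. Under hypotheses on the residual representation, they prove that a Hida family without complex multiplication has only finitely many split members. If the whole family were split, its members of weight one would be classical by the gluing theorem of Buzzard and Taylor \cite{BT,Buz}, and they show that this is impossible. Hence a certain power series is non-zero, but this says nothing about how many zeros it has. We keep their idea of passing to weight one, and we use Buzzard's way of gluing. What we add is a quantitative form of the argument, which needs only an approximate identity at a single point of weight one in each family. There are three steps.
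\begin{enumerate}
\item We define a map of Iwasawa modules whose rank drops at every split form. At a point of weight one with character of conductor $p^2$, each split form contributes $1/(p-1)$ to the valuation of its maximal minors.
\item We show that two ordinary forms of weight one which are companions modulo $p^m$ glue modulo roughly $p^{m/5}$. The residue theorem turns this into linear congruences for their Fourier coefficients.
\item These congruences have algebraic coefficients of small height. Their matrix has full rank, because there are no classical cusp forms of this weight and character. The product formula finishes the proof.
\end{enumerate}
The control of norms in (2) is in the spirit of Kassaei \cite{Kas}. Step (3) amounts to a bound for torsion in the coherent cohomology of weight one, whose Galois-theoretic meaning is explained in \cite{CG}.

Theorem \ref{thm:main} falls short of answering Greenberg's question. It bounds the number of exceptions, not their weights, and it decides nothing about a given form. The restriction on $N$ matters in step (3): at other levels there may be classical forms of weight one with wildly ramified character at $p$.

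\section{Proof of the theorem}

All implied constants in the proof of Theorem \ref{thm:main} are absolute and effective. If $p\mid N$, then $\rho_f$ is semistable and not crystalline at $p$, so it is not split. We therefore assume $p\nmid N$. A split form is then ordinary, since $\rho_f$ is crystalline with Hodge--Tate weights $0$ and $k-1$.

Let $v$ be the valuation with $v(p)=1$. Put $L=Np^2$, $\zeta=e^{2\pi i/p^2}$ and $\cO=\Z_p[\zeta]$, and let $\varpi$ be a uniformizer of $\cO$. The letter $\eps$ always denotes an odd Dirichlet character of conductor exactly $p^2$. There are $(p-1)^2/2$ of these. They take values in $\cO$ and have order divisible by $p$.

\subsection{Hida families and congruences in weight one}

We normalize $p$-adic weights so that a classical form of weight $k$ and character $\eps$ has weight $n\mapsto n^k\eps(n)$. Let $S^\ord_\kappa$ be the module of ordinary Katz $p$-adic cusp forms over $\cO$ of weight $\kappa$ and tame level $\Gamma_0(N)$. When $\kappa(n)=n\eps(n)$ we write $S^\ord_\eps$. The operator $U=U_p$ is an automorphism of these modules.

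Fix an even class $i$ modulo $p-1$. Let $\Lambda=\Z_p[[T]]$, and let $\bk:\Z_p^\times\to\Lambda^\times$ be the character which is $n\mapsto n^i$ on roots of unity and sends $1+p$ to $1+T$. Put $\bk'(n)=n^2\bk(n)^{-1}$. Hida theory \cite[\S3.2]{Hid1} gives the following facts, for $\bk'$ as well as for $\bk$.
\begin{itemize}
\item The module $S(\bk)$ of ordinary cusp forms of weight $\bk$ is finite free over $\Lambda$. Its specialization at any $\cO$-valued weight $\kappa$ of $\Lambda$ is $S^\ord_\kappa$.
\item Its reduction modulo the maximal ideal is the ordinary part of the space of cusp forms modulo $p$ of level $\Gamma_0(N)$ and a fixed weight $k_0$, with $4\leq k_0\leq p+1$.
\end{itemize}
By the valence formula, the rank of $S(\bk)$ is at most $(p+1)\psi(N)/12$. The same formula gives:
\begin{equation}\label{eq:sturm}
\parbox{0.85\textwidth}{if $f\in S^\ord_\eps$ is non-zero modulo $\varpi$, then for some cyclic subgroup $C$ of order $N$ the expansion of $f$ at $(\Tate(q),C)$ has a unit coefficient in degree at most $(p+1)/12$.}
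\end{equation}

\begin{lemma}\label{lem:companion}
Let $f\in S_k(\Gamma_0(N))$ be a newform which is split at $p$. There is an ordinary $p$-adic cusp form $g$ over $\bar\Q_p$, of weight $2-k$ and tame level $\Gamma_0(N)$, with $a_n(f)=n^{k-1}a_n(g)$ whenever $p\nmid n$.
\end{lemma}

\begin{proof}
Let $\alpha$ be the unit root of the Hecke polynomial at $p$, and let $f_\beta$ be the refinement with $U$-eigenvalue $\beta=p^{k-1}/\alpha$. By \cite[Theorem 1.1.3]{BE}, $f_\beta=\theta^{k-1}g$ with $g$ overconvergent of weight $2-k$ and tame level $\Gamma_1(N)$.

The kernel of $\theta^{k-1}$ consists of forms with constant $q$-expansion. On it $U=1$, and $\alpha\neq1$. So there is a unique choice of $g$ with $Ug=\alpha^{-1}g$. By uniqueness, $g$ is fixed by the diamond operators, and $T_\ell g=\ell^{1-k}a_\ell(f)g$ for $\ell\nmid Np$. But $T_\ell$ multiplies the constant terms of $g$ by $1+\ell^{1-k}$, and $a_\ell(f)\neq1+\ell^{k-1}$. Hence these constant terms vanish.
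\end{proof}

We call $(f,g)\in S^\ord_\eps\oplus S^\ord_{\eps^{-1}}$ a \emph{companion pair of depth $m$}, where $m\geq0$ is rational, if
\[
v\bigl(a_n(f)-\eps(n)a_n(g)\bigr)\geq m\qquad\text{whenever }p\nmid n.
\]
The forms $f$ and $g$ need not be eigenforms.

\begin{proposition}\label{prop:depth}
Suppose that $\eps(n)=n^{i-1}$ on the roots of unity in $\Z_p$. Let $R$ be the sum of $s_k(N,p)$ over a finite set of weights $k\equiv i\bmod p-1$. Then $S^\ord_\eps\oplus S^\ord_{\eps^{-1}}$ has an $\cO$-basis $(f_j,g_j)$, $1\leq j\leq r$, of companion pairs of depths $m_j$, where
\[
r\leq\frac{(p+1)\psi(N)}6\qquad\text{and}\qquad\sum_j m_j\geq\frac R{p-1}.
\]
\end{proposition}

\begin{proof}
Let $r$ be the rank of $S(\bk)\oplus S(\bk')$, and consider the $\Lambda$-linear map
\[
\Psi:S(\bk)\oplus S(\bk')\to\prod_{p\nmid n}\Lambda,\qquad(\mathbf f,\mathbf g)\mapsto\bigl(a_n(\mathbf f)-n^{-1}\bk(n)a_n(\mathbf g)\bigr)_n .
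\]
The weight $k$ corresponds to $T=T_k:=(1+p)^k-1$. Pair the ordinary refinement of each split newform of weight $k$ with the form given by Lemma \ref{lem:companion}. This gives $s_k(N,p)$ independent vectors in the kernel of $\Psi$ at $T_k$. Every $r\times r$ minor of $\Psi$ is therefore divisible in $\Lambda$ by $\prod_k(T-T_k)^{s_k(N,p)}$.

The weight $n\mapsto n\eps(n)$ corresponds to $T_\eps=(1+p)\eps(1+p)-1$, and $v(T_\eps-T_k)=1/(p-1)$ for every $k$. So at $T_\eps$ all these minors have valuation at least $R/(p-1)$. Choose a basis adapted to the elementary divisors of $\Psi$ at $T_\eps$, and let the $m_j$ be their valuations. If an elementary divisor is zero, take the corresponding $m_j$ as large as needed.
\end{proof}

\subsection{Analytic continuation with bounds}

Let $Y$ be the complete modular curve over $\Q$ which classifies triples $x=(E,C,P)$, with $C$ cyclic of order $N$ and $P$ a point of order $p^2$. A section $F$ of $\omega^w$ has character $\eps$ if $F(E,C,cP)=\eps(c)F(E,C,P)$. Each level structure $s=(C,P)$ on $\Tate(q)$ gives an expansion $F_s$ in powers of $q^{1/L}$, with respect to the canonical differential. The usual $q$-expansion is the one at $s=(\mu_N,\zeta)$.

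We regard $Y$ as a Berkovich curve over $\C_p$. The semi-abelian model of $E$ defines a valuation $v$ on the fibres of $\omega$. For an isogeny $\pi:E\to E/D$, let $\deg D$ be the valuation of $\pi^*$ on invariant differentials. Let $t(E)$ be the minimum of $p/(p+1)$ and the valuation of the Hasse invariant. The theory of the canonical subgroup \cite[\S3]{Kat}, \cite[\S3]{Buz} says that one subgroup of order $p$ has degree $1-t(E)$ and the other $p$ have degree $t(E)/p$. Put
\[
a(x)=\deg\bigl(E[p]/\langle pP\rangle\bigr)=1-\deg\langle pP\rangle,\qquad b(x)=\deg\bigl(\langle P\rangle/\langle pP\rangle\bigr).
\]
These are the degrees of two distinct subgroups of $E/\langle pP\rangle$. Therefore
\begin{equation}\label{eq:legs}
b>\frac1{p+1}\ \Rightarrow\ a=\frac{1-b}p=t(E),\qquad a>\frac1{p+1}\ \Rightarrow\ b=\frac{1-a}p.
\end{equation}
Outside the supersingular locus, $(a,b)$ is $(0,1)$, $(0,0)$ or $(1,0)$. We call such points, and the cusps among them, \emph{multiplicative}, \emph{mixed} or \emph{\'etale} accordingly.

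The supersingular locus is open, and its boundary lies above the Gauss point of the $j$-line. Each point $\eta$ above the Gauss point is the boundary of the residue disc of a cusp. The valuation of a section at $\eta$ is the infimum of the valuations of its coefficients at that cusp. By Igusa's irreducibility theorem \cite[Chapters 12, 13]{KM}, the cusp may be chosen with $C=\mu_N$, and only one $\eta$ is multiplicative.

\begin{lemma}\label{lem:max}
Let $\Omega$ be an open subset of the supersingular locus, and let $h$ be a section of $\omega^w$ on an analytic domain containing its closure. Let $\phi$ be an affine function of $a$ and $b$ with rational coefficients. If $v(h)\geq\phi$ on $\partial\Omega$, then $v(h)\geq\phi$ on $\Omega$.
\end{lemma}

\begin{proof}
Locally on the supersingular locus, the Hodge bundles of $E$, $E/\langle pP\rangle$ and $E/\langle P\rangle$ have generators of valuation zero. So $a$ and $b$ are locally the valuations of invertible analytic functions. A positive multiple of $v(h)-\phi$ is thus locally the valuation of an analytic function, and the maximum modulus principle applies.
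\end{proof}

We use two correspondences. The first is
\[
(UF)(E,C,P)=\frac1p\sum_D\pi_D^*F(E/D,\pi_DC,\pi_DP),
\]
where $D$ runs over the subgroups of order $p$ other than $\langle pP\rangle$. The isomorphism $E/E[p]\simeq E$ shows that every point in this sum has $b$ equal to $\deg\langle pP\rangle=1-a(x)$. Hence
\begin{equation}\label{eq:U}
v(F)\geq-B\text{ on }\{b\geq1-\tau\}\quad\Longrightarrow\quad v(UF)\geq-B-1\text{ on }\{a\leq\tau\}.
\end{equation}
The second is
\[
(wF)(E,C,P)=\pi^*F(E/\langle P\rangle,\pi C,\pi P'),
\]
where $\pi$ is the quotient map and the Weil pairing of $P$ and $P'$ is $\zeta$. We normalize the pairing so that $e(\zeta,q^{1/p^2})=\zeta$ on $\Tate(q)$. The operator $w$ exchanges $a$ and $b$, inverts characters, and does not decrease valuations.

Put $W(\tau)=\{b\geq1-\tau\}$ for $0\leq\tau\leq3/4$. By \eqref{eq:legs}, $W(\tau)\subset\{a\leq\tau/p\}$.

\begin{lemma}\label{lem:bound}
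Every $f\in S^\ord_\eps$ extends to a section of $\omega$ on $W(3/4)$ with $v(f)\geq-2$. Consequently $Uf$ is defined on $\{a\leq3/4\}$, satisfies $v(Uf)\geq-3$ there, and vanishes at all cusps of that region.
\end{lemma}

\begin{proof}
The form $f$ is a section on $W(0)$ with character $\eps$ and $v(f)\geq0$. It is overconvergent. Indeed, overconvergent sections are dense, the ordinary projector preserves them because $U$ acts compactly on them, and the ordinary space is finite dimensional. Since $U$ is bijective on $S^\ord_\eps$, repeated use of \eqref{eq:U} extends $f$ to $W(3/4)$.

Let $B\geq0$ be the least number such that $v(f)\geq-B$ on $W(3/4)$ for all $f\in S^\ord_\eps$. Lemma \ref{lem:max}, applied to $\{1/4<b<1\}$, gives $v(f)\geq-\frac43B(1-b)$ on $W(3/4)$. So $v(f)\geq-B/p$ on $W(3/(4p))$. By \eqref{eq:U} and the surjectivity of $U$, we get $B\leq1+B/p$, whence $B\leq2$. The last assertions follow from \eqref{eq:U} and the vanishing of $f$ at the multiplicative cusps.
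\end{proof}

\subsection{Approximate gluing and residues}

Choose an integer $u$ prime to $p$ with $\eps(1+p)=\zeta^{pu}$. The function $c\mapsto\eps(c)\zeta^{-c}$ is constant on the class $c\equiv u\bmod p$. Call its value $\gamma$; it is a root of unity. For $(f,g)\in S^\ord_\eps\oplus S^\ord_{\eps^{-1}}$, define sections of character $\eps$ by
\[
H_\infty=Uf\ \text{ on }\{a\leq3/4\},\qquad H_0=-\gamma p^{-1}w(Ug)\ \text{ on }\{b\leq3/4\}.
\]
By Lemma \ref{lem:bound}, both have valuation at least $-4$ and vanish at the cusps. The comparison of their expansions below is in essence Buzzard's \cite{Buz}.

\begin{lemma}\label{lem:glue}
If $(f,g)$ is a companion pair of depth $m$, then $v(H_\infty-H_0)\geq m/5-4$ on $\{b=1/2\}$.
\end{lemma}

\begin{proof}
Up to diamond operators, the mixed cusps with $C=\mu_N$ are given by
\[
E=\Gm/Q^{\Z},\qquad Q=\zeta^{-pd}y^p,\qquad P=y,
\]
where $y$ is a local parameter and $d$ is an integer prime to $p$. Call this the cusp $d$. The subgroups in the definition of $U$ are generated by the points $\zeta^{-c}y$, for $c\in\Z/p^2$ with $c\equiv d\bmod p$. The quotient is $\Tate(\zeta^{-c}y)$, and $P$ maps to $\zeta^c$. So the expansion of $H_\infty$ at the cusp $d$ is
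\begin{equation}\label{eq:mixed}
\sum_na_n(f)y^n\cdot\frac1p\sum_{c\equiv d}\eps(c)\zeta^{-cn}=\gamma\sum_{dn\equiv u\ (p)}\eps(n)^{-1}a_n(f)y^n.
\end{equation}

The $p$-th power map identifies $E/\langle P\rangle$ with $\Gm/y^{p\Z}$, and it multiplies the canonical differential by $p$. If $z^{p^2}=Q^j$ and $z'^{\,p^2}=Q^{j'}$, the Weil pairing on $E$ is $e(z,z')=z^{j'}/z'^{\,j}$. It follows that $\pi P'=y^{d'}\zeta^{-1}$, where $dd'\equiv1\bmod p$. Thus $d\cdot\pi P'=\zeta^{-d}y$, and $(E/\langle P\rangle,d\cdot\pi P')$ is the cusp $-d$ with parameter $\zeta^{-d}y$.

Replacing $\eps$ by $\eps^{-1}$ replaces $u$ by $-u$ and $\gamma$ by $-\gamma^{-1}$. By \eqref{eq:mixed} for $g$, the expansion of $w(Ug)$ at the cusp $d$ is
\[
-p\,\eps(d)\,\gamma^{-1}\sum_{dn\equiv u\ (p)}\eps(n)\zeta^{-dn}a_n(g)y^n=-p\sum_{dn\equiv u\ (p)}a_n(g)y^n.
\]
Therefore $h=H_\infty-H_0$ has the expansion
\[
\gamma\sum_{dn\equiv u\ (p)}\bigl(\eps(n)^{-1}a_n(f)-a_n(g)\bigr)y^n.
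\]
So $v(h)\geq m$ at every mixed point above the Gauss point.

Let $\Omega$ be the supersingular part of $\{a<3/4,\ b<3/4\}$, and put $\phi_0=(1-1/p)/4$. A point of $\partial\Omega$ is either a mixed point above the Gauss point, or has $a=3/4$ or $b=3/4$. In the last two cases $1-a-b=\phi_0$ by \eqref{eq:legs}. Hence
\[
v(h)\geq m(1-a-b-\phi_0)-4
\]
on $\partial\Omega$, and so on $\Omega$ by Lemma \ref{lem:max}. The set $\{b=1/2\}$ lies in $\Omega$, and there $1-a-b=2\phi_0$. Finally $\phi_0>1/5$.
\end{proof}

We pair the glued section with meromorphic forms of weight one. Let $\Phi$ be the form $\Delta(p^2z)$, that is,
\[
\Phi(E,C,P)=p^{-24}\pi^*\Delta(E/\langle P\rangle).
\]
It vanishes exactly at the cusps, and $v(\Phi)\leq0$ at points of good reduction. Let $s=(C,P)$ be a level structure on $\Tate(q)$, and let $p^j$ be the order of $\langle P\rangle\cap\mu_{p^2}$. Then $\Phi_s=p^{12j-24}\Delta(q_s)$, where $q_s$ is a root of unity times $q^{\nu_s}$ and $\nu_s=p^{2j-2}$. So for $F\in S_{13}(Y)$,
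\begin{equation}\label{eq:polar}
(F/\Phi)_s=p^{24-12j}q_s^{-1}F_s+(\text{terms of positive degree}).
\end{equation}

Let $J_\eps$ be the space of families $\xi=(\xi_s)$ with the following properties. Each $\xi_s$ is a combination of the powers $q^\nu$ with $\nu\in L^{-1}\Z$ and $0<\nu<\nu_s$. The family is equivariant for the action of $\mu_L$ on $q^{1/L}$, and $\xi_{(C,cP)}=\eps(c)\xi_{(C,P)}$. These are the cuspidal jets of character $\eps$ along the divisor of $\Phi$. For $F\in S_{13}(Y)$ of character $\eps^{-1}$, put
\[
\langle\xi,F\rangle=\sum_s\CT\bigl(\xi_s\cdot(F/\Phi)_s\bigr),
\]
where $\CT$ is the constant term. Define $\xi(f,g)\in J_\eps$ by truncating the expansions of $H_\infty$ at the multiplicative $s$, and those of $H_0$ at all other $s$.

\begin{proposition}\label{prop:residue}
Let $(f,g)$ be a companion pair of depth $m$. Let $F\in S_{13}(Y)$ have character $\eps^{-1}$, and suppose that all the $F_s$ are $p$-integral. Then
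\[
v\bigl(\langle\xi(f,g),F\rangle\bigr)\geq m/5-4.
\]
\end{proposition}

\begin{proof}
Put $G=F/\Phi$. By Lemma \ref{lem:max}, $v(F)\geq0$ on the supersingular locus, and so $v(G)\geq0$ there.

Put $t_0=1/(2p)$. By \eqref{eq:legs}, the part of $Y$ where $t(E)\leq t_0$ is the disjoint union of $\{b\geq1/2\}$ and a set on which $b\leq1/(p+1)$. Let $H$ be $H_\infty$ on the first piece and $H_0$ on the second. The part where $t(E)\geq t_0$ lies in $\{b\leq1/2\}$, so $H_0$ is defined on it. Taking traces, we obtain forms of weight two and level one:
\[
A(E)=\sum_{C,P}(HG)(E,C,P)\ \text{ for }t(E)\leq t_0,
\]
\[
A'(E)=\sum_{C,P}(H_0G)(E,C,P)\ \text{ for }t(E)\geq t_0.
\]
When $t(E)=t_0$, only points with $b=1/2$ contribute to $A-A'$. So $v(A-A')\geq m/5-4$ there, by Lemma \ref{lem:glue}. Since $H$ vanishes at the cusps and $G_s$ has order greater than $-\nu_s$, the constant term of $A$ is $\langle\xi(f,g),F\rangle$.

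Pull back to the Legendre family, and use the Kodaira--Spencer isomorphism to view $A$ and $A'$ as differentials on the $\lambda$-line. At points of good reduction this preserves valuations, with $v(d\lambda)=0$. The Hasse invariant has simple zeros, so $\{t\geq t_0\}$ is a union of closed discs of radius $p^{-t_0}$.

The differential $A$ is defined outside the corresponding open discs. Its only poles are at the three cusps, each with residue $2\CT(A)$. By the residue theorem, $-6\CT(A)$ is the sum of the residues of $A$ along the circles $t=t_0$. As $A'$ is holomorphic on the closed discs, these are also the residues of $A-A'$. They have valuation at least $m/5-4$, and $6$ is a unit.
\end{proof}

\subsection{Heights and the number of companion points}

\begin{lemma}\label{lem:wtone}
There is no non-zero cusp form of weight one, level $L$ and character $\eps$. Consequently, if $\xi\in J_\eps$ satisfies $\langle\xi,F\rangle=0$ for all $F$, then $\xi=0$.
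\end{lemma}

\begin{proof}
Suppose there is a newform of this weight and character, of level dividing $L$. By \cite{DS} it has an irreducible Artin representation $\rho$, with determinant $\eps$ and conductor equal to its level. If a prime $\ell\mid N$ divided the conductor, it would do so exactly once. Inertia at $\ell$ would then fix a line and act non-trivially on the quotient, so $\eps$ would be ramified at $\ell$. Hence $\rho$ is unramified outside $p$.

The level is now the conductor of $\eps$, so inertia at $p$ acts by $1\oplus\eps$. Its projective image is cyclic of order at least $7$. This excludes the groups $A_4$, $S_4$ and $A_5$, so the projective image of $\rho$ is dihedral. The corresponding quadratic field must ramify at $p$, so the image of inertia contains a reflection. But a cyclic subgroup of a dihedral group which contains a reflection has order two. This is a contradiction.

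For the second assertion, let $Z$ be the reduced divisor of cusps. The forms $F/\Phi$, for $F\in S_{13}(Y)$, are the sections of $\omega(\operatorname{div}\Phi-Z)$. Our pairing is twice the residue pairing between their polar parts and cuspidal jets. Since $\Omega^1_Y=\omega^2(-Z)$, Serre duality shows that a jet which annihilates all these polar parts comes from $H^0(Y,\omega(-Z))$. Now take components of character $\eps$.
\end{proof}

The space of cusp forms of weight $13$, level $L$ and character $\eps^{-1}$ has the basis
\[
\mathcal B_\eps=\{L^{26}F_0(ez)\},
\]
where $F_0$ runs over the normalized newforms of this weight and character, of levels $L_0\mid L$, and $e\mid L/L_0$. It has $O(p^2\psi(N))$ elements.

\begin{lemma}\label{lem:height}
For $F\in\mathcal B_\eps$ and every $s$, the coefficients of $F_s$ are algebraic integers. Those in degree at most $p^2$ have complex absolute value at most $L^{O(1)}$.
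\end{lemma}

\begin{proof}
Write $F=L^{26}F_1$. The $q$-expansion of $F_1$ has algebraic integer coefficients, with $|a_n|\leq n^{13}$.

Fix a prime $\ell$ and any embedding $\bar\Q\subset\C_\ell$. If $\ell\nmid L$, integrality at $\ell$ is the $q$-expansion principle. Suppose that $\ell^e$ divides $L$ exactly, with $e\geq1$, and put
\[
\Xi=\Delta(\ell^ez)^\ell/\Delta(\ell^{e-1}z).
\]
This form has weight $12(\ell-1)$. It vanishes only at the cusps where the level subgroup of order $\ell^e$ is $\mu_{\ell^e}$. At points of good reduction, $|\Xi|_\ell\leq\ell^{12e\ell}$.

By Igusa's theorem, the residue discs of those cusps have a common boundary point. There $|\Xi|_\ell=1$ and $|F_1|_\ell\leq1$. The function $F_1^{12(\ell-1)}/\Xi^{13}$ has no poles outside these discs, so it is bounded by $1$ outside them, by the maximum principle. Hence $|F_1|_\ell\leq\ell^{13e\ell/(\ell-1)}\leq\ell^{26e}$ at all points above the Gauss point. This proves integrality.

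Over $\C$ we have $(F_1)_s=F_1|M$ for some $M\in\mathrm{SL}_2(\Z)$ whose bottom row $(c,d)$ is $O(L^2)$. From $|F_1(z)|\ll(\operatorname{Im}z)^{-14}$ we get
\[
|(F_1|M)(z)|\ll|cz+d|^{15}(\operatorname{Im}z)^{-14}.
\]
Computing Fourier coefficients on the segment $[0,L]+ip^{-2}$ gives the bound.
\end{proof}

The space $J_\eps$ is an eigenspace for a monomial action of $(\Z/p^2)^\times\times\mu_L$. So it has a basis of vectors with disjoint supports whose non-zero coefficients are roots of unity. This basis is unique up to order and roots of unity. Let $\Pi_\eps$ be the matrix of the pairing $\langle\ ,\ \rangle$, with rows indexed by this basis and columns by $\mathcal B_\eps$.

By Lemma \ref{lem:wtone}, the rows of $\Pi_\eps$ are linearly independent. In particular $\dim J_\eps\ll p^2\psi(N)$. By \eqref{eq:polar} and Lemma \ref{lem:height}, its entries are algebraic integers of absolute value at most $L^{O(1)}$. Let $\mu(\eps)<\infty$ be the least valuation of a maximal minor of $\Pi_\eps$.

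\begin{proposition}\label{prop:liouville}
We have $\sum_\eps\mu(\eps)\ll p^4\psi(N)\log2N$.
\end{proposition}

\begin{proof}
The curve $Y$, the form $\Phi$ and the Tate curve are defined over $\Q$. An element $\sigma\in\Gal(\bar\Q/\Q)$ permutes the level structures $s$. It carries our two bases for $\eps$ to those for $\sigma\eps$, up to roots of unity. So $\sigma(\Pi_\eps)$ is obtained from $\Pi_{\sigma\eps}$ by permuting rows and columns and multiplying them by roots of unity.

Let $D$ be a non-zero maximal minor of $\Pi_\eps$. For every $\sigma$ we then have
\[
v(\sigma D)\geq\mu(\sigma\eps),\qquad\log|\sigma D|\ll p^2\psi(N)\log L.
\]
The norm of $D$ is a non-zero rational integer. Therefore the average of $\mu$ over the Galois orbit of $\eps$ is
\[
\ll p^2\psi(N)\frac{\log L}{\log p}\ll p^2\psi(N)\log2N.
\]
There are fewer than $p^2$ characters $\eps$, and the result follows.
\end{proof}

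\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $K$. For each even class $i$ modulo $p-1$, let $R_i$ be the sum of $s_k(N,p)$ over $k\leq K$ with $k\equiv i$. There are no forms of odd weight, so it suffices to bound $\sum_iR_i$ independently of $K$.

Take $\eps$ and a basis $(f_j,g_j)$ as in Proposition \ref{prop:depth}, with $R=R_i$. Then $(g_j,f_j)$ is a companion pair of depth $m_j$ for $\eps^{-1}$. Put
\[
\xi_j=\bigl(\xi(f_j,g_j),\xi(g_j,f_j)\bigr)\in J_\eps\oplus J_{\eps^{-1}},\qquad1\leq j\leq r.
\]
Up to roots of unity, the coordinates of $\xi_j$ at the multiplicative cusps are the coefficients of $Uf_j$ and $Ug_j$ in degrees less than $p^2$. They are integral. By \eqref{eq:sturm} and the bijectivity of $U$, the matrix of these coordinates has rank $r$ over the residue field. So we can replace $r$ vectors of our basis of $J_\eps\oplus J_{\eps^{-1}}$ by $\xi_1,\dots,\xi_r$, in such a way that the change of basis has unit determinant.

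This change does not affect the valuations of the maximal minors of $\Pi_\eps\oplus\Pi_{\eps^{-1}}$. By Proposition \ref{prop:residue}, the row belonging to $\xi_j$ has valuation at least $m_j/5-4$. The other rows are integral. Hence
\[
\mu(\eps)+\mu(\eps^{-1})\geq\sum_j\Bigl(\frac{m_j}5-4\Bigr)\geq\frac{R_i}{5(p-1)}-\frac{2(p+1)\psi(N)}3.
\]
Each class $i$ arises from exactly $p-1$ characters $\eps$. Summing over all $\eps$ gives
\[
\sum_iR_i\leq10\sum_\eps\mu(\eps)+O\bigl(p^3\psi(N)\bigr),
\]
and Proposition \ref{prop:liouville} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Theorem \ref{thm:main}, a pair $(N,p)$ accounts for at most $cp^4\psi(N)\log2N$ exceptional weights. For (a), use $\sum_{p\leq X^{1/5}}p^4\ll X/\log X$. For (b), put $Z=X^{1-\delta}$. Since $\sum_{N\leq M}\psi(N)\ll M^2$,
\[
\sum_{N^2p^5\leq Z}p^4\psi(N)\log2N\ll Z\log X\sum_{p\leq X}\frac1p\ll Z(\log X)^2.\qedhere
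\]
\end{proof}

\end{document}
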